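\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Entropy of semiclassical measures for manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Anantharaman and Nonnenmacher in every dimension: on a compact manifold with Anosov geodesic flow, each semiclassical measure $\mu$ satisfies
$$h_{KS}(\mu,g)\geq\frac12\int_{S^*M}\sum_j\chi_j^+(\rho)\,d\mu(\rho).$$
The same bound holds in nonpositive curvature, and on any manifold without conjugate points whose unstable Green bundle is continuous at $\mu$-almost every point. The proof applies to quasimodes of width $o(\hbar/|\log\hbar|)$. For these, we show by an example that the continuity assumption cannot be removed.
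\end{abstract}

\maketitle

\section{Introduction}

Throughout this article, $M$ is a smooth compact connected Riemannian manifold without boundary, of dimension $d\geq2$. We write $\Delta$ for its Laplacian and $g^t$ for the geodesic flow on $S^*M$. We are interested in the phase space distribution of high frequency eigenfunctions and, more generally, of sequences $(\psi_\hbar)_{\hbar\to0}$ such that
\begin{equation}\label{quasi}
\|\psi_\hbar\|_{L^2}=1,\qquad \|(\hbar^2\Delta+1)\psi_\hbar\|_{L^2}=o\left(\frac{\hbar}{|\log\hbar|}\right).
\end{equation}
Along a subsequence, there is a $g^t$-invariant probability measure $\mu$ on $S^*M$ such that
$$\forall a\in\mathcal C_c^\infty(T^*M),\qquad \langle\Op_\hbar(a)\psi_\hbar,\psi_\hbar\rangle\longrightarrow\int_{S^*M}a\,d\mu,$$
where $\Op_\hbar$ is any semiclassical quantization~\cite{Zw}. We call every such $\mu$ a \emph{semiclassical measure}. The limits of exact eigenfunctions are a special case.

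In negative curvature, the Liouville measure is the limit of a density one subsequence of any eigenbasis~\cite{Sn,Ze,CdV}, and Rudnick and Sarnak conjectured that eigenfunctions have no other limit~\cite{RS}. Two kinds of restrictions are known without arithmetic assumptions. On negatively curved surfaces, the limits have full support~\cite{DJ,DJN}. On manifolds with Anosov geodesic flow, they have positive entropy, by a theorem of Anantharaman~\cite{An}. We refer to~\cite{No} for a recent survey. Our subject is the size of this entropy.

\subsection{Kolmogorov-Sinai entropy}

For an invariant probability measure $\mu$, let $h_{KS}(\mu,g)$ be the entropy of $g^1$, and set
$$\Lambda(\mu):=\int_{S^*M}\sum_j\chi_j^+(\rho)\,d\mu(\rho),$$
where the $\chi_j^+$ are the positive Lyapunov exponents, counted with multiplicity. Ruelle's inequality reads $h_{KS}(\mu,g)\leq\Lambda(\mu)$~\cite{Ru}. For semiclassical measures of Anosov manifolds, Anantharaman, Koch and Nonnenmacher~\cite{AN,AKN} obtained
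\begin{equation}\label{AKN}
h_{KS}(\mu,g)\geq\Lambda(\mu)-\frac{d-1}{2}\lambda_{\max},
\end{equation}
where $\lambda_{\max}$ is the maximal expansion rate of the flow. The right-hand side equals $\Lambda(\mu)/2$ in constant curvature, but it may be negative in general. Anantharaman and Nonnenmacher conjectured that $\Lambda(\mu)/2$ is always a lower bound, and they raised the same question for manifolds without conjugate points~\cite{AN}.

Rivi\`ere proved this bound for Anosov surfaces~\cite{R1}, and then for nonpositively curved surfaces~\cite{R2}. In higher dimension, lower bounds of the form $\sum_j\max(\chi_j^+-\lambda_{\max}/2,0)$ were obtained for locally symmetric spaces by Anantharaman and Silberman~\cite{AS}, and for linear maps of tori by Rivi\`ere~\cite{R3}. To our knowledge, the conjecture has remained open in variable curvature for all $d\geq3$. Our first result settles it, and extends the theorem of~\cite{R2} to all dimensions.

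\begin{theo}\label{t:main}
Suppose that $M$ has an Anosov geodesic flow, or nonpositive sectional curvature, or no focal points. Then every semiclassical measure $\mu$ satisfies
\begin{equation}\label{half}
h_{KS}(\mu,g)\geq\frac12\Lambda(\mu).
\end{equation}
\end{theo}

For example, on a complex hyperbolic manifold of complex dimension $n$ with curvature in $[-4,-1]$, one has $\Lambda(\mu)=2n$. The bounds of~\cite{AKN,AS} give $h_{KS}(\mu,g)\geq1$, while~\eqref{half} gives $h_{KS}(\mu,g)\geq n$. By Ruelle's inequality, closed geodesics then carry at most half of the mass of $\mu$. The constant $1/2$ is attained in the analogous problem for quantum cat maps~\cite{FND}.

Theorem~\ref{t:main} follows from an estimate valid on every manifold without conjugate points. Such a manifold carries an unstable Green bundle $E^u$, whose definition is recalled in section~\ref{s:classical}. Let $\mathcal D\subset S^*M$ be the set of points where $E^u$ is discontinuous.

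\begin{theo}\label{t:general}
Suppose that $M$ has no conjugate points. For every $\epsilon>0$, there is a constant $C_\epsilon$, depending only on $\epsilon$ and $M$, such that every semiclassical measure $\mu$ satisfies
$$h_{KS}(\mu,g)\geq\frac12\Lambda(\mu)-\epsilon-C_\epsilon\,\mu(\mathcal D).$$
In particular,~\eqref{half} holds whenever $\mu(\mathcal D)=0$.
\end{theo}

The set $\mathcal D$ can be nonempty~\cite{BBB}, and this is the obstacle pointed out in~\cite{R2}. Our last result shows that the obstacle is real.

\begin{theo}\label{t:counter}
There are a smooth compact surface without conjugate points, a hyperbolic closed geodesic $\gamma$ on it, and a sequence satisfying~\eqref{quasi} whose semiclassical measure is $\mu=\frac12(\delta_\gamma+\delta_{-\gamma})$. For this measure, $h_{KS}(\mu,g)=0$ and $\Lambda(\mu)=1$.
\end{theo}

Here $\delta_{\pm\gamma}$ are the invariant probability measures on $\gamma$ with its two orientations.

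\begin{rema}
The states of theorem~\ref{t:counter} are quasimodes. We do not know whether~\eqref{half} can fail for exact eigenfunctions when $\mu(\mathcal D)>0$. The theorem shows that a proof of~\eqref{half} in that case would have to use more than~\eqref{quasi}.
\end{rema}

The proofs in~\cite{AN,AKN,R1,R2} estimate the entropy of a quantum partition. They must stop at an Ehrenfest time, which is dictated by the largest Lyapunov exponent. We use no partition. We add a term $z\Op_\hbar(a)$ to the generator of the Schr\"odinger flow, and we propagate up to the time $T=\mathcal K|\log\hbar|$, with $\mathcal K$ arbitrarily large. The resulting propagator is unitary when $\Re z=0$, and it is controlled by a topological pressure when $\Re z=1$. The three lines theorem then bounds its derivative at $z=0$. Tested on $\psi_\hbar$, this derivative is $T(\int a\,d\mu+o(1))$, and a convex duality turns the bound into~\eqref{half}.

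Both ingredients have precedents. Our pressure estimate is a version of the hyperbolic dispersion estimates of~\cite{An,AN,NZ}, and it is closest to Schenck's estimate for damped waves in negative curvature~\cite{Sch}. As in~\cite{Be}, we work on the universal cover. Complex interpolation already underlies the uncertainty principle of~\cite{AN}. The idea of differentiating the interpolation inequality at the unitary edge of the strip is borrowed from the multivariate Golden--Thompson inequality of Sutter, Berta and Tomamichel~\cite{SBT}.

\subsection{Organization of the article}

Section~\ref{s:classical} recalls the geometry of manifolds without conjugate points and introduces two smooth substitutes for the unstable Riccati solution. In section~\ref{s:proof}, we state the main estimate and deduce theorems~\ref{t:main} and~\ref{t:general} from it. The estimate is proved in section~\ref{s:estimate}. Section~\ref{s:counter} contains the proof of theorem~\ref{t:counter}. The facts we need on topological pressure are collected in the appendix.

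\section{Classical setting}\label{s:classical}

Until the end of section~\ref{s:estimate}, $M$ has no conjugate points and its sectional curvatures lie in $[-\kappa^2,\kappa^2]$, with $\kappa>0$. We identify vectors and covectors. The geodesic with initial velocity $\rho$ is denoted by $\gamma_\rho$, and Jacobi fields are always orthogonal to the geodesic.

\subsection{Riccati solutions and the Green bundle}

For $s>0$, the Jacobi fields along $\gamma_\rho$ that vanish at time $-s$ are those with $J'(0)=U_s(\rho)J(0)$. Here $U_s(\rho)$ is a symmetric endomorphism of $\rho^\perp$, continuous in $(s,\rho)$. It is the second fundamental form of a sphere of radius $s$ in the universal cover $\widetilde M$. By~\cite{Gr,Eb},
\begin{equation}\label{riccati}
\|U_s(\rho)\|\leq\kappa\coth(\kappa s),\qquad U_s(\rho)\ \text{decreases to a limit}\ U^u(\rho)\ \text{as}\ s\to+\infty.
\end{equation}
The graph of $U^u$ is the unstable Green bundle $E^u$. It is invariant under the flow, and $\mathcal D$ is the set of discontinuity points of $U^u$.

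Put $U_\infty:=U^u$. For $0<s\leq\infty$ and $L\geq0$, let $Y_s(\rho,L)$ be the invertible map $J(0)\mapsto J(L)$ on the fields with $J'(0)=U_s(\rho)J(0)$. Let $\mu$ be an invariant probability measure. According to Freire and Ma\~n\'e~\cite{FM}, at $\mu$-almost every point, $E^u$ contains the Oseledets spaces with positive exponents and is contained in the sum of those with nonnegative exponents. Since $\log|\det Y_\infty(\rho,L)|=\int_0^L\tr U^u(g^t\rho)\,dt$, this gives
\begin{equation}\label{FM}
\Lambda(\mu)=\int\tr U^u\,d\mu,\qquad \lim_{L\to\infty}\frac1L\log^+\|Y_\infty(\rho,L)^{-1}\|=0\quad\mu\text{-a.e.}
\end{equation}

If the flow is Anosov, then $M$ has no conjugate points~\cite{Kl} and $E^u$ is the strong unstable bundle~\cite{Eb}, which is continuous. The bundle $E^u$ is also continuous on manifolds without focal points~\cite{Es}, a class that contains all nonpositively curved manifolds. So $\mathcal D=\emptyset$ in these cases, and theorem~\ref{t:main} follows from theorem~\ref{t:general}.

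\subsection{Regularization of the unstable Riccati solution}

The set $\mathcal D$ enters the proof only through the next lemma. The function $\phi$ bounds the volume growth of spheres from below, and the function $q$ bounds their focusing from above.

\begin{lemm}\label{l:reg}
Let $\mu$ be an invariant probability measure and let $\delta>0$. There are $\phi,q\in\mathcal C^\infty(S^*M)$ such that
\begin{equation}\label{phiq}
-d\kappa\leq\phi\leq\tr U^u,\qquad\int\phi\,d\mu\geq\Lambda(\mu)-2d\kappa\,\mu(\mathcal D)-\delta,\qquad q>0,\qquad\int q\,d\mu\leq2\kappa\,\mu(\mathcal D)+\delta,
\end{equation}
and with the following property. For each $r_0>0$, there is $C$ such that every Jacobi field along any $\gamma_\rho$ with $J(0)=0$ satisfies
\begin{equation}\label{focus}
|J(s_1)|\leq C\,|J(s_2)|\exp\int_{s_1}^{s_2}q(g^s\rho)\,ds,\qquad r_0\leq s_1\leq s_2.
\end{equation}
\end{lemm}

\begin{proof}
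We have $|\tr U^u|\leq(d-1)\kappa$. The lower semicontinuous envelope of $\tr U^u$ obeys the same bound and equals $\tr U^u$ outside $\mathcal D$. Approximating it from below by smooth functions and using~\eqref{FM}, we obtain $\phi$.

Now set $\lambda_s(\rho):=L^{-1}\log^+\|Y_s(\rho,L)^{-1}\|$. By~\eqref{riccati}, $0\leq\lambda_s\leq2\kappa$ for $s\geq1/\kappa$. By~\eqref{FM}, we can fix $L$ so that $\int\lambda_\infty\,d\mu<\delta/2$. For $S\geq1/\kappa$, let $\bar\lambda_S$ be the upper semicontinuous envelope of $\sup_{s\geq S}\lambda_s$.

Suppose that $\rho\notin\mathcal D$, $\rho_n\to\rho$ and $s_n\to\infty$. For each fixed $S$ and large $n$, we have $U^u(\rho_n)\leq U_{s_n}(\rho_n)\leq U_S(\rho_n)$. Hence $U_{s_n}(\rho_n)\to U^u(\rho)$. This shows that $\bar\lambda_S$ decreases to $\lambda_\infty$ outside $\mathcal D$. We can therefore fix $S$ with $\int\bar\lambda_S\,d\mu<2\kappa\mu(\mathcal D)+\delta$. By upper semicontinuity, there is a smooth $q>\bar\lambda_S$ whose integral obeys the same bound.

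Let $J$ be a nonzero Jacobi field with $J(0)=0$, and put $l(s):=\log|J(s)|$. By construction,
$$l(s)-l(s+L)\leq L\,q(g^s\rho)\qquad(s\geq S).$$
Moreover $|l'|\leq\kappa\coth(\kappa r_0)$ on $[r_0,\infty)$. Integrating the displayed inequality over $[s_1,s_2]$ and dividing by $L$ gives~\eqref{focus} for $s_1\geq\max(S,r_0)$. The bound on $l'$ covers the remaining values of $s_1$.
\end{proof}

\section{Proof of theorem~\ref{t:general}}\label{s:proof}

\subsection{Spectral cutoff and quantization}

Let $r_{\rm inj}$ be the injectivity radius of $M$. Fix a Schwartz function $\zeta$ with $\zeta(0)=1$, whose Fourier transform is supported in $[t_0/2,t_0]$ for a small $t_0>0$. Set
$$\Pi_\hbar:=\zeta\big(\hbar^{-1}-\sqrt{-\Delta}\big).$$
By~\cite[Lemma 5.1.3]{So}, there are $0<r_0<r_1<r_{\rm inj}/4$ such that
\begin{equation}\label{sogge}
\Pi_\hbar\psi(y)=\hbar^{-\frac{d-1}2}\int_Me^{\frac i\hbar\operatorname{dist}(x,y)}b_\hbar(x,y)\psi(x)\,dx+R_\hbar\psi(y),\qquad\|R_\hbar\|_{L^2\to L^2}=O(\hbar^\infty),
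\end{equation}
where $b_\hbar$ is bounded in $\mathcal C^\infty(M\times M)$ and supported in $\{r_0<\operatorname{dist}(x,y)<r_1\}$. These data depend only on $M$.

We use a Weyl quantization along geodesics. Fix a smooth cutoff $\zeta_0\geq0$ that equals $1$ near $0$ and vanishes on $[r_0/4,\infty)$. For nearby points $y,y'$, let $(y'',v'')$ be the position and velocity at time $1/2$ of the short geodesic $[0,1]\to M$ from $y$ to $y'$. For real $a\in\mathcal C_c^\infty(T^*M)$, let $A=\Op_\hbar(a)$ have the kernel
$$(2\pi\hbar)^{-d}\,\zeta_0(\operatorname{dist}(y,y'))\int_{T^*_{y''}M}e^{-\frac i\hbar\langle\xi,v''\rangle}a(y'',\xi)\,d\xi.$$
This is a selfadjoint pseudodifferential operator with principal symbol $a$. The change of variables $y'=\exp_y(\hbar v)$ gives
\begin{equation}\label{kernel}
Au(y)=\int_{T_yM}\mathcal A(y,\hbar v,v)\,u(\exp_y\hbar v)\,dv,\qquad\int_{T_yM}\mathcal A(y,0,v)\,e^{i\langle\xi,v\rangle}dv=a(y,\xi).
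\end{equation}
The function $\mathcal A(y,v',v)$ is smooth and independent of $\hbar$. It vanishes for $|v'|\geq r_0/4$, and it decays rapidly in $v$ together with all its derivatives. Formula~\eqref{kernel} also defines $A$ on $\widetilde M$, and this lift commutes with summation over the deck group.

\subsection{The weighted propagator}

For $z\in\mathbb C$ and $t\geq0$, define
$$H:=-\frac{\hbar^2\Delta+1}{2\hbar},\qquad\mathcal U_z(t):=\exp\big(t(-iH+zA)\big).$$
Since $A$ is bounded, $\mathcal U_z(t)$ is an entire function of $z$. It is unitary when $\Re z=0$. Our symbols will satisfy $a\leq1+d\kappa$. By the sharp G\aa rding inequality~\cite{Zw}, we then have $A\leq\omega:=2+d\kappa$ for small $\hbar$. Differentiating $\|\mathcal U_z(t)u\|^2$ in $t$, we get
\begin{equation}\label{trivial}
\|\mathcal U_z(t)\|\leq e^{\omega t},\qquad0\leq\Re z\leq1.
\end{equation}

Here is the main estimate. The topological pressure $\mathcal P$ is defined in appendix~\ref{s:pressure}.

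\begin{theo}\label{t:estimate}
For every $\mathcal K>0$, there is $\beta>0$, depending only on $\mathcal K$ and $M$, with the following property. Let $F\in\mathcal C^\infty(S^*M)$ satisfy $F\leq1$ and $\mathcal P(F)\leq0$. Let $\phi,q$ be given by lemma~\ref{l:reg}, and let $a\in\mathcal C_c^\infty(T^*M)$ be real, with
\begin{equation}\label{symbol}
a=F+\tfrac12\phi-\beta q\quad\text{on }S^*M,\qquad a\leq1+d\kappa\quad\text{on }T^*M.
\end{equation}
Then, for all $\delta',\tau>0$, there is $C$ such that, for small $\hbar$ and $T=\mathcal K|\log\hbar|$,
$$\|\mathcal U_z(T)\Pi_\hbar\|_{L^2\to L^2}\leq C\,\hbar^{-\frac{d-1}2}e^{\delta'T}\qquad\text{whenever }\Re z=1,\ |\Im z|\leq\tau.$$
\end{theo}

It is important that $\beta$ does not depend on $F$, $\phi$ or $q$. We postpone the proof to section~\ref{s:estimate}.

\subsection{Applying the three lines theorem}

\begin{prop}\label{p:lines}
Let $\mathcal K$ and $a$ be as in theorem~\ref{t:estimate}. Every semiclassical measure $\mu$ satisfies
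$$\int a\,d\mu\leq\frac{d-1}{2\mathcal K}.$$
\end{prop}

\begin{proof}
Let $(\psi_\hbar)$ satisfy~\eqref{quasi} and converge to $\mu$. Then $\|H\psi_\hbar\|=o(1/T)$. By the spectral theorem,
$$\|\Pi_\hbar\psi_\hbar-\psi_\hbar\|\leq C\|H\psi_\hbar\|,\qquad\|\mathcal U_0(t)\psi_\hbar-\psi_\hbar\|\leq t\|H\psi_\hbar\|.$$
So $u_\hbar:=\Pi_\hbar\psi_\hbar/\|\Pi_\hbar\psi_\hbar\|$ satisfies
\begin{equation}\label{stationary}
\sup_{0\leq t\leq T}\|\mathcal U_0(t)u_\hbar-\psi_\hbar\|\longrightarrow0.
\end{equation}
Fix $\delta'>0$ and consider the entire function
$$f(z):=e^{\delta'Tz^2}\big\langle\mathcal U_z(T)u_\hbar,\,\mathcal U_0(T)u_\hbar\big\rangle,$$
the scalar product being linear in its first argument. By~\eqref{trivial}, $f$ is bounded on the strip $0\leq\Re z\leq1$. By unitarity, $|f|\leq1$ on the line $\Re z=0$.

Choose $\tau$ with $\delta'(\tau^2-1)\geq\omega$. On the line $\Re z=1$, we use~\eqref{trivial} when $|\Im z|\geq\tau$ and theorem~\ref{t:estimate} when $|\Im z|\leq\tau$. This gives
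$$|f(z)|\leq B:=C\hbar^{-\frac{d-1}2}e^{2\delta'T}\qquad(\Re z=1).$$
The three lines theorem yields $|f(\theta)|\leq B^\theta$ for $0\leq\theta\leq1$. As $f(0)=1$, we deduce that $\Re f'(0)\leq\log B$.

On the other hand, Duhamel's formula and~\eqref{stationary} give
$$f'(0)=\int_0^T\big\langle A\,\mathcal U_0(t)u_\hbar,\,\mathcal U_0(t)u_\hbar\big\rangle\,dt=T\left(\int a\,d\mu+o(1)\right).$$
Dividing by $T$ and letting $\hbar\to0$, we find $\int a\,d\mu\leq\frac{d-1}{2\mathcal K}+2\delta'$. Finally, $\delta'$ is arbitrary.
\end{proof}

\subsection{The conclusion}

Given $\epsilon>0$, take $\mathcal K:=(d-1)/(2\epsilon)$ and let $\beta$ be given by theorem~\ref{t:estimate}. Let $\mu$ be a semiclassical measure and let $\delta>0$. Lemma~\ref{l:dual} provides a smooth $F\leq1$ with $\mathcal P(F)\leq0$ and $-\int F\,d\mu\leq h_{KS}(\mu,g)+\delta$. Lemma~\ref{l:reg} provides $\phi$ and $q$. Since $F+\frac12\phi-\beta q\leq1+d\kappa$, this function has an extension $a$ satisfying~\eqref{symbol}. Proposition~\ref{p:lines} and~\eqref{phiq} now give
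$$h_{KS}(\mu,g)+\delta\geq\frac12\int\phi\,d\mu-\beta\int q\,d\mu-\epsilon\geq\frac12\Lambda(\mu)-\epsilon-(d+2\beta)\kappa\,\mu(\mathcal D)-\Big(\frac12+\beta\Big)\delta.$$
As $\beta$ does not depend on $\delta$, we may let $\delta\to0$. This proves theorem~\ref{t:general} with $C_\epsilon=(d+2\beta)\kappa$. \qed

\section{Proof of the main estimate}\label{s:estimate}

By~\eqref{sogge}, it is enough to propagate spherical waves. We do so on $\widetilde M$, where they never form caustics. The derivatives of their phases and amplitudes may grow along geodesics that focus, and the damping term $-\beta q$ is there to compensate for this growth.

Fix an integer $N\geq\omega\mathcal K$. The value of $\beta$ will be chosen in terms of $N$. We assume throughout that $\Re z=1$ and $|\Im z|\leq\tau$. Constants $C$ may depend on $a,F,\phi,q,\beta,N,\tau$, but not on $\hbar$, $z$, the time or the points involved.

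\subsection{Derivatives along a spherical front}

Fix $x\in\widetilde M$ and put $r:=\operatorname{dist}(x,\cdot)$. This function is smooth away from $x$. Let $X:=\nabla r$, let $\Phi^t$ be the flow of $X$, and set $\rho(y):=(y,dr(y))$. Then $\rho(\Phi^ty)=g^t\rho(y)$. The Hessian $\nabla^2r(y)$ vanishes on $X$ and equals $U_{r(y)}(\rho(y))$ on $X^\perp$. Hence
\begin{equation}\label{hessian}
|\nabla^2r|\leq C\ \text{ on }\{r\geq r_0/2\},\qquad\Delta r(y)\geq\tr U^u(\rho(y))\geq\phi(\rho(y)).
\end{equation}
On $\{r\geq r_0\}$, introduce the weight
$$m(y):=\exp\int_0^{r(y)-r_0}q(g^{-s}\rho(y))\,ds\geq1.$$
The differential of $\Phi^{-s}$ preserves $X$ and transports the Jacobi fields that vanish at $x$. From~\eqref{focus} and $\min q>0$, we obtain, for $0\leq s\leq r(y)-r_0$,
\begin{equation}\label{weight}
\|d\Phi^{-s}(y)\|\leq Cm(y),\qquad m(\Phi^{-s}y)\leq m(y),\qquad1+r(y)\leq Cm(y).
\end{equation}

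We consider tensor fields on the region $\{(t,y):t\geq0,\ r(y)\geq r_0+t\}$, possibly depending on $x$, $z$ and $\hbar$. Such a field $B$ is called \emph{tempered} if
$$\forall k\geq0,\qquad|\nabla^kB(t,y)|\leq C_k\,m(y)^{p_k},$$
where $\nabla$ acts on $y$, and where \emph{the exponents $p_k$ do not depend on $a,F,\phi,q,\beta$ or $\tau$}. Sums, contracted products and derivatives of tempered fields are tempered.

\begin{lemm}\label{l:tempered}
(i) The form $dr$ is tempered.

(ii) If $c(t,y)$ is a function such that $c(0,\cdot)$ and $(\partial_t+X)c$ are tempered, then $c$ is tempered.
\end{lemm}

\begin{proof}
Let $\mathcal L_X$ be the Lie derivative. If a covariant $k$-tensor satisfies $(\partial_t+\mathcal L_X)B=E$, then
\begin{equation}\label{transport}
B(t)=(\Phi^{-s})^*B(t-s)+\int_0^s(\Phi^{-s'})^*E(t-s')\,ds'.
\end{equation}
By~\eqref{weight}, if $E$ and the initial value of $B$ are $O(m^p)$, then $B=O(m^{p+k+1})$.

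(i) The tensors $\nabla r$ and $\nabla^2r$ are bounded. For $k\geq3$, differentiate the identity $\frac12|dr|^2=\frac12$ exactly $k$ times, in directions $e_1,\dots,e_k$. After commuting covariant derivatives, the terms containing $\nabla^{k+1}r$ or $\nabla^kr$ add up to
$$(\nabla_X\nabla^kr)(e_1,\dots,e_k)+\sum_{i=1}^k\nabla^kr(e_1,\dots,\nabla_{e_i}X,\dots,e_k)=(\mathcal L_X\nabla^kr)(e_1,\dots,e_k).$$
Thus $\mathcal L_X\nabla^kr$ is a universal polynomial in the $\nabla^jr$ with $1\leq j<k$, the curvature tensor and its covariant derivatives. The curvature terms are bounded because $M$ is compact. For the same reason, $\nabla^kr$ is bounded on $\{r=r_0\}$, uniformly in $x$. We conclude by induction on $k$, applying~\eqref{transport} to the time independent tensor $\nabla^kr$ with $s=r(y)-r_0$.

(ii) The operator $\mathcal L_X$ commutes with $\nabla$ on functions. On tensors, $[\mathcal L_X,\nabla]$ has order zero, and its coefficients are linear in $\nabla^2X$ and in the curvature contracted with $X$. They are tempered by (i). Consequently,
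$$(\partial_t+\mathcal L_X)\nabla^kc-\nabla^k(\partial_t+X)c$$
is a linear combination of the $\nabla^jc$ with $j<k$, with tempered coefficients. We conclude by induction on $k$, applying~\eqref{transport} with $s=t$.
\end{proof}

By (i) and the chain rule, any smooth function or tensor defined on $S^*M$ becomes tempered when it is evaluated at $\rho(y)$.

\subsection{Action of $A$ on a spherical wave}

The next lemma is the usual stationary phase expansion. We prove it because we need a remainder in which the phase and the amplitude are differentiated at the same point.

\begin{lemm}\label{l:pdo}
There are differential operators $D_1,\dots,D_{2N-1}$ of order less than $2N$, with tempered coefficients, such that for every $b\in\mathcal C_c^\infty(\{r>r_0\})$,
$$e^{-\frac i\hbar r}A\big(e^{\frac i\hbar r}b\big)=(a\circ\rho)\,b+\sum_{j=1}^{2N-1}\hbar^jD_jb+R(b).$$
The remainder is supported within distance $r_0/4$ of the support of $b$. For some $p$ depending only on $N$, it satisfies
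$$\|R(b)\|_\infty\leq C\hbar^N\sup_y\ m(y)^p\sum_{l\leq2N}|\nabla^lb(y)|.$$
\end{lemm}

\begin{proof}
We may assume that $y$ is within distance $r_0/4$ of the support of $b$. For $v\in T_y\widetilde M$, put
$$\varphi(s):=r(\exp_ysv)-r(y)-s\,dr(y)v,\qquad G(s):=\mathcal A(y,sv,v)\,e^{\frac i\hbar\varphi(s)}\,b(\exp_ysv).$$
By~\eqref{kernel}, the quantity to be expanded is $\int e^{i\,dr(y)v}G(\hbar)\,dv$. We apply Taylor's formula to $G$ on $[0,\hbar]$, with a remainder of order $2N$.

Apart from the exponential, each term of $G^{(n)}(s)$ is a product of a derivative of $\mathcal A(y,sv,v)$, a derivative of $b(\exp_ysv)$, and factors $\varphi^{(k)}(s)/\hbar$. Only the range $s|v|<r_0/4$ contributes. In this range,~\eqref{hessian} gives $|\varphi'(s)|/\hbar\leq C|v|^2$ for $s\leq\hbar$, and $\varphi'(0)=0$. There are at most $n/2$ factors with $k\geq2$. For those, $\varphi^{(k)}(s)$ is the tensor $\nabla^kr$ \emph{at the point $\exp_ysv$}, evaluated on the velocity of the geodesic.

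For $n=2N$, these remarks bound the Taylor remainder by
$$C\hbar^N(1+|v|)^{-d-1}\sup_{y'}\ m(y')^p\sum_{l\leq2N}|\nabla^lb(y')|,$$
where we used lemma~\ref{l:tempered} (i) and the rapid decay of $\mathcal A$. For $1\leq n<2N$, the term $\hbar^nG^{(n)}(0)$ is a polynomial in $\hbar$ with powers between $n/2$ and $n$. After integration in $v$, its coefficients are differential operators applied to $b$. Their own coefficients are polynomials in the $\nabla^kr(y)$, multiplied by smooth tensors evaluated at $\rho(y)$, so they are tempered. The term $n=0$ gives $a(\rho(y))b(y)$ by~\eqref{kernel}.
\end{proof}

\subsection{Evolution of a WKB state}

Let $Q:=\partial_t+iH-zA$. Since $|dr|=1$,
$$e^{-\frac i\hbar r}(\partial_t+iH)\big(e^{\frac i\hbar r}b\big)=\Big(\partial_t+X+\frac12\Delta r-\frac{i\hbar}2\Delta\Big)b.$$
We look for $b$ in the form $e^\Theta c$, with
$$\Theta(t,y):=\int_0^t\Big(z\,a\circ\rho-\frac12\Delta r\Big)(\Phi^{-s}y)\,ds.$$
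The function $\Theta$ vanishes at $t=0$ and solves $(\partial_t+X)\Theta=z\,a\circ\rho-\frac12\Delta r$. So it is tempered by lemma~\ref{l:tempered}. It follows that the differential operators
$$L_1:=e^{-\Theta}\Big(\frac i2\Delta+zD_1\Big)e^\Theta,\qquad L_j:=z\,e^{-\Theta}D_je^\Theta\quad(2\leq j<2N)$$
have tempered coefficients. Lemma~\ref{l:pdo} gives
\begin{equation}\label{conj}
e^{-\frac i\hbar r}Q\big(e^{\frac i\hbar r}e^\Theta c\big)=e^\Theta\Big((\partial_t+X)c-\sum_{j=1}^{2N-1}\hbar^jL_jc\Big)-zR(e^\Theta c).
\end{equation}

Let $c_0(0,\cdot)$ be the lift of the amplitude $b_\hbar(x,\cdot)$ of~\eqref{sogge} to the ball $\{r<r_1\}$. Define $c_0,\dots,c_{N-1}$ by
$$(\partial_t+X)c_0=0,\qquad(\partial_t+X)c_j=\sum_{l=1}^jL_lc_{j-l},\quad c_j(0,\cdot)=0\quad(j\geq1).$$
Each $c_j(t,\cdot)$ is supported in the shell $\mathcal S_t:=\{r_0+t<r<r_1+t\}$, and each $c_j$ is tempered by lemma~\ref{l:tempered}. Set
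$$\widetilde u:=e^{\frac i\hbar r}e^\Theta\sum_{j<N}\hbar^jc_j,$$
extended by zero outside $\mathcal S_t$. For this function, the terms of order less than $\hbar^N$ cancel in~\eqref{conj}. Hence there is an exponent $p(N)>0$, independent of $a,F,\phi,q,\beta,\tau$, such that
$$|\widetilde u(t,y)|\leq C\,m(y)^{p(N)}|e^{\Theta(t,y)}|,\qquad\|Q\widetilde u(t)\|_\infty\leq C\hbar^N\sup_{y\in\mathcal S_t}m(y)^{p(N)}|e^{\Theta(t,y)}|.$$

On $\mathcal S_t$, the difference $r(y)-t$ is bounded. Using $\Re z=1$,~\eqref{symbol} and~\eqref{hessian}, we find
$$|e^{\Theta(t,y)}|\leq\exp\int_0^t(F-\beta q)(g^{-s}\rho(y))\,ds\leq C\,m(y)^{-\beta}\exp\int_0^tF(g^{-s}\rho(y))\,ds.$$
We now choose $\beta:=p(N)$. Since $F\leq1$, we arrive at
\begin{equation}\label{wkb}
|\widetilde u(t,y)|\leq C\exp\int_0^tF(g^{-s}\rho(y))\,ds,\qquad\|Q\widetilde u(t)\|_\infty\leq C\hbar^Ne^t.
\end{equation}

\subsection{Summation over the deck group}

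For $y\in M$, let $u_x(t,y)$ be the sum of $\widetilde u(t,\widetilde y)$ over the lifts $\widetilde y$ of $y$. Denoting the projection of $x$ by the same letter, we have $u_x(0,y)=e^{\frac i\hbar\operatorname{dist}(x,y)}b_\hbar(x,y)$.

The function $Q\widetilde u(t)$ is supported in $\{r\leq t+2r_1\}$. By volume comparison, this ball contains at most $Ce^{d\kappa t}$ lifts of $y$. Duhamel's formula,~\eqref{trivial} and~\eqref{wkb} therefore give
\begin{equation}\label{error}
\|\mathcal U_z(T)u_x(0)-u_x(T)\|_{L^2}\leq C\hbar^N\int_0^Te^{\omega(T-t)}e^{(1+d\kappa)t}\,dt\leq C\hbar^Ne^{\omega T}\leq C.
\end{equation}

To bound $u_x(T,y)$, consider the vectors $g^{-T}\rho(\widetilde y)$, where $\widetilde y\in\mathcal S_T$ ranges over the lifts of $y$. We claim that their projections to $S^*M$ are $(T,r_{\rm inj}/2)$-separated. Suppose that two of the corresponding geodesics of $M$ stay within distance $r_{\rm inj}/2$ during $[0,T]$. Their lifts start in $\{r<r_1\}$, hence at distance less than $r_{\rm inj}/2$. By continuity, the lifts stay within distance $r_{\rm inj}/2$ up to time $T$. Their endpoints are lifts of the same point, so they coincide. This proves the claim.

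Since $\mathcal P(F)\leq0$, it follows from~\eqref{wkb} and~\eqref{separated} that $|u_x(T,y)|\leq Ce^{\delta'T}$, with $C$ now depending also on $\delta'$. Together with~\eqref{error}, this gives $\|\mathcal U_z(T)u_x(0)\|_{L^2}\leq Ce^{\delta'T}$, uniformly in $x$. Finally, by~\eqref{sogge} and~\eqref{trivial},
$$\|\mathcal U_z(T)\Pi_\hbar\psi\|_{L^2}\leq C\hbar^{-\frac{d-1}2}e^{\delta'T}\|\psi\|_{L^1}+O(\hbar^\infty)\,e^{\omega T}\|\psi\|_{L^2}.$$
As $M$ is compact and $e^{\omega T}=\hbar^{-\omega\mathcal K}$, theorem~\ref{t:estimate} follows. \qed

\section{Proof of theorem~\ref{t:counter}}\label{s:counter}

In the spirit of Ballmann, Brin and Burns~\cite{BBB}, we add positive curvature along one geodesic of a hyperbolic surface, until a Jacobi field on it decays in both time directions. We also impose a symmetry. It produces closed geodesics that converge to $\gamma\cup-\gamma$ and whose Lyapunov exponents tend to zero.

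\subsection{Construction of the metric}

Double a one-holed hyperbolic torus along its geodesic boundary $\gamma$. The elliptic involution of the torus extends to an isometric involution $\iota$ of the resulting surface. It preserves the orientations of the surface and of $\gamma$. Let $p\notin\gamma$ be a fixed point of $\iota$, and let $p'$ be its mirror image in $\gamma$, which is also fixed. In the hyperbolic plane, choose a lift $\widetilde\gamma$, and lifts $\widetilde p,\widetilde p'$ that are symmetric with respect to $\widetilde\gamma$ and at distance $\operatorname{dist}(p,\gamma)$ from it.

Let $\sigma$ be the geodesic with $\sigma(0)=\widetilde p$ and $\sigma(+\infty)=\widetilde\gamma(+\infty)$. Let $\sigma_*$ be the ray from $\widetilde p'$ to $\widetilde\gamma(-\infty)$. We use the same names for their projections. The distance to $\widetilde\gamma$ decreases strictly along both rays, and $\sigma(-t)=\iota\sigma(t)$ on the surface. So $\sigma_*$ avoids $p$, and $\sigma$ passes through $p$ only once. Fix $\ell>0$ so small that the open ball $B(p,5\ell)$ is embedded and disjoint from $\gamma$, $\sigma_*$ and $\sigma(\{|t|\geq5\ell\})$. In this ball we use Fermi coordinates $(t,x)$ along $\sigma$. The metric is $dx^2+\cosh^2x\,dt^2$, and $\iota(t,x)=(-t,-x)$.

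Take an even function $V\geq0$ in $\mathcal C_c^\infty((-\ell,\ell))$, scaled so that the lowest eigenvalue of $-\partial_t^2+1-V$ on $\mathbb R$ is $0$. The ground state $j$ is even and positive, and it is proportional to $e^{-|t|}$ for $|t|\geq\ell$. We normalize it by $j(0)=1$.

Take also an even function $\Omega\in\mathcal C_c^\infty((-1,1))$ such that, for some $\alpha\in(0,1/2)$,
$$\Omega(0)=0,\qquad\Omega''(0)=1,\qquad\Omega''(v)\leq1-2\alpha v^2\quad(|v|\leq1).$$
To construct $\Omega''$, start from a narrow even bump with a strict nondegenerate maximum $1$ at $0$. Then add a small even function supported in $\{1/2<|v|<1\}$, so that $\int_0^1\Omega''=\int_0^1v\,\Omega''=0$.

For small $\eta>0$, we replace the metric in $B(p,5\ell)$ by
$$dx^2+G^2dt^2,\qquad G(t,x):=\cosh x-\eta^2V(t)\,\Omega(x/\eta).$$
The new metric differs from the hyperbolic one only in the box $\mathcal R:=\{|t|\leq\ell,\ |x|\leq\eta\}$, and the difference is $O(\eta)$ in the $\mathcal C^1$ norm. The map $\iota$ is still an isometry, and $\sigma$ and $\gamma$ are still geodesics. Write the curvature as $K=-G_{xx}/G=-1+W$. Then $W$ is even in $x$ and vanishes outside $\mathcal R$. In $\mathcal R$, it equals $V(t)(\Omega''(x/\eta)+O(x^2))$. For small $\eta$, we thus have
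\begin{equation}\label{curv}
W(t,0)=V(t),\qquad W(t,x)\leq V(t)\big(1-\alpha\min(1,x^2/\eta^2)\big).
\end{equation}
In these coordinates, a unit speed geodesic satisfies $\ddot x=(G_x/G)(1-\dot x^2)$ and $G^2\dot t^2+\dot x^2=1$. Hence, uniformly in $\eta$,
\begin{equation}\label{geod}
|\ddot x|\leq C|x|,\qquad|\dot t|=1+O(x^2+\dot x^2).
\end{equation}

\subsection{Absence of conjugate points}

\begin{lemm}\label{l:ncp}
For small $\eta$, the new metric has no conjugate points, and every closed geodesic through $p$ is hyperbolic.
\end{lemm}

\begin{proof}
In this proof, constants do not depend on $\eta$, and balls refer to the hyperbolic metric. Along $\sigma$, the function $j$ is a positive Jacobi field, so $\sigma$ has no conjugate points. Let $c$ be any other geodesic. For an interval $I$ and a real function $u$, put
$$\mathcal I_I(u):=\int_I\big(\dot u^2+u^2-W(c(s))u^2\big)\,ds.$$
A \emph{visit} is a component of $c^{-1}(B(p,3\ell))$ during which $c$ meets $\mathcal R$. Visits have bounded length, by the $\mathcal C^1$ closeness of the metrics. To each visit we will attach an interval $I$ that contains the times of the visit spent in $\mathcal R$, and such that $\mathcal I_I\geq0$ without boundary conditions. We will then check that these intervals are disjoint.

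\emph{Transversal visits.} Suppose that $|\dot x|\geq\sqrt\eta$ at some time $s_0$ of the visit with $c(s_0)\in\mathcal R$. By~\eqref{geod}, $c$ leaves the strip $\{|x|\leq\eta\}$ within time $O(\sqrt\eta)$ in both directions. It does not come back during the visit, since $|x|$ is convex along $c$ outside the strip. The interval $I:=[s_0-\ell,s_0+\ell]$ lies in the visit, and
$$\int_IWu^2\leq C\sqrt\eta\,\sup_Iu^2\leq\frac12\int_I(\dot u^2+u^2).$$

\emph{Tangential visits.} Otherwise, $|x|+|\dot x|=O(\sqrt\eta)$ during the visit. After shifting time and applying $\iota$ if necessary, we have $t(0)=0$ and $\dot t>0$. Put
$$\delta:=|x(0)|+|\dot x(0)|>0,\qquad\vartheta:=\min(1,\delta^2/\eta^2).$$
Note that $\delta^2/\vartheta=\max(\delta^2,\eta^2)=O(\eta)$. By~\eqref{geod}, on $[-4\ell,4\ell]$ the quantity $|x|+|\dot x|$ is comparable to $\delta$, and $t(s)=s+O(\eta\vartheta)$.

Fix an interval $I_0$ on which $V$ is bounded below by a positive constant. Since $|\ddot x|\leq C|x|$, we have $\sup_{I_0}|\dot x|\leq C\sup_{I_0}|x|$. Hence $|x|\geq\delta/C$ on a subinterval $I_1\subset I_0$ of length at least $1/C$. By~\eqref{curv},
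\begin{equation}\label{margin}
W(c(s))\leq V(s)-C^{-1}\vartheta\,\mathbf 1_{I_1}(s)+C\eta\vartheta,\qquad|s|\leq2\ell.
\end{equation}

Let $I:=[-L,L]$ with $L:=L_0+\frac12\log(1/\vartheta)$, where $L_0\geq4\ell$ is a constant fixed below. As long as $c$ does not return to $\mathcal R$, it is a hyperbolic geodesic for $|s|\geq2\ell$. Therefore
\begin{equation}\label{shadow}
\operatorname{dist}(\dot c(s),\dot\sigma(s))\leq C\delta e^{|s|}\leq Ce^{L_0}\sqrt\eta,\qquad|s|\leq L.
\end{equation}
By the choice of $\ell$, this prevents any return during $I$ when $\eta$ is small. So~\eqref{shadow} holds on all of $I$, the interval $I$ meets only one component of $c^{-1}(B(p,3\ell))$, and $W(c(s))=0$ for $2\ell\leq|s|\leq L$.

Write $u=jv$. An integration by parts and an explicit minimization give
$$\int_{-2\ell}^{2\ell}\big(\dot u^2+(1-V)u^2\big)=\int_{-2\ell}^{2\ell}j^2\dot v^2-u(2\ell)^2-u(-2\ell)^2,\qquad\int_{2\ell}^L(\dot u^2+u^2)\geq\tanh(L-2\ell)\,u(2\ell)^2,$$
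and similarly on $[-L,-2\ell]$. Let $\|v\|:=\sup_{[-2\ell,2\ell]}|v|$. Using~\eqref{margin} and $\vartheta\leq1$, we get
$$\mathcal I_I(u)\geq\int_{-2\ell}^{2\ell}j^2\dot v^2+\frac\vartheta C\int_{I_1}v^2-C\big(\eta\vartheta+e^{-2L}\big)\|v\|^2\geq\vartheta\Big(\frac1{C'}-C\eta-Ce^{-2L_0}\Big)\|v\|^2.$$
The last bracket is positive if we choose $L_0$ large and then $\eta$ small.

\emph{Disjointness.} A transversal interval lies in its own visit, and a tangential interval meets no other visit. So only two tangential intervals could overlap. Let $\mathcal F$ be the closure of the union of the forward orbits of $\pm\dot\sigma(0)$. Since $\iota$ preserves the orientation of $\gamma$, the set $\mathcal F$ consists of these two half-orbits and of the oriented orbit $\gamma$. The closure of the backward orbits is $-\mathcal F$, and $\mathcal F\cap-\mathcal F=\{\pm\dot\sigma(0)\}$. These compact sets do not depend on $\eta$.

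If two tangential intervals overlap, pick a common time $s$ between their centers. By~\eqref{shadow}, $\dot c(s)$ is $O(\sqrt\eta)$-close to both $\mathcal F$ and $-\mathcal F$. For small $\eta$, this forces $c(s)\in B(p,3\ell)$. Then $s$ belongs to both visits, a contradiction.

Since $W(c(s))=0$ outside the intervals, the index form $\mathcal I_{\mathbb R}$ is nonnegative on compactly supported functions. So $c$ has no conjugate points.

Finally, let $c$ be a closed geodesic through $p$. The surface is orientable and the unstable Jacobi field does not vanish, so the monodromy of $c$ has positive eigenvalues. If $c$ were not hyperbolic, it would carry a nonzero periodic Jacobi field $u$, whose index over a period is zero. Choose the intervals $I$ periodically. Then $\mathcal I_I(u)=0$ for each of them. By the estimates above, $u$ vanishes on an interval, which is impossible.
\end{proof}

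From now on $\eta$ is fixed, and constants may depend on it.

\subsection{Closed geodesics with small Lyapunov exponents}

\begin{lemm}\label{l:closed}
There are closed geodesics $c_n$ through $p$ whose Lyapunov exponents $\chi_n$ tend to $0$, and such that $\delta_{c_n}\to\frac12(\delta_\gamma+\delta_{-\gamma})$.
\end{lemm}

\begin{proof}
We work in the upper half-plane, with $\widetilde\gamma$ the imaginary axis oriented towards $0$. Multiplication by $e^{-|\gamma|}$ is a deck transformation, where $|\gamma|$ is the length of $\gamma$. Consider the geodesic of the new metric that leaves $\widetilde p$ at a small angle $\theta$ with $\sigma$. Near time $2\ell$, it coincides with a hyperbolic geodesic $\widehat c_\theta$. Let $\xi(\theta)\in\mathbb R$ be the forward endpoint of $\widehat c_\theta$, so that $\xi(0)=0$.

The Jacobi field of this variation vanishes at time $0$. It is therefore not a multiple of $j$, and it grows exponentially. This means that $\xi'(0)\neq0$. Near $0$, the curve $\widehat c_\theta$ is a graph $\Re w=\xi(\theta)+O((\Im w)^2)$. By the intermediate value theorem, for large $n$ there are $\theta_n$ and $L_n$ with
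$$\widehat c_{\theta_n}(L_n)=e^{-n|\gamma|}\widetilde p',\qquad L_n=n|\gamma|+O(1),\qquad\theta_n=O(e^{-L_n}).$$
The beginning of the segment $\widehat c_{\theta_n}([2\ell,L_n])$ converges to $\sigma$. Modulo deck transformations, its end converges to $\sigma_*$ run backwards. In between, it stays close to $\widetilde\gamma$ by convexity. So its projection avoids $\mathcal R$ for large $n$. We obtain a geodesic $c_n$ of the new metric with $c_n(0)=p$ and $c_n(L_n)=p'$, which follows the oriented geodesic $\gamma$ for most of the time interval $[0,L_n]$.

The differential of $\iota$ is $-\mathrm{Id}$ at $p$ and at $p'$. Hence $\iota c_n(s)=c_n(-s)=c_n(2L_n-s)$. Thus $c_n$ is $2L_n$-periodic and $\delta_{c_n}\to\frac12(\delta_\gamma+\delta_{-\gamma})$.

Let $u,v$ be the Jacobi fields along $c_n$ with $(u,\dot u)(0)=(1,0)$ and $(v,\dot v)(0)=(0,1)$. On $[0,2\ell]$, we have $x=O(\theta_n)$ and $t=s+O(\theta_n^2)$. As $W$ is even in $x$, the curvature along $c_n$ is $-1+V(s)+O(\theta_n^2)$ there. So $u=j+O(\theta_n^2)$ in $\mathcal C^1([0,2\ell])$. The curvature is $-1$ on $[2\ell,L_n]$, and therefore
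$$\dot u(L_n)=O\big(e^{-L_n}+\theta_n^2e^{L_n}\big)=O(e^{-L_n}),\qquad v(L_n)=O(e^{L_n}).$$
The curvature along $c_n$ is symmetric about $s=L_n$. The monodromy over $[0,2L_n]$ is thus
$$\begin{pmatrix}\dot v&v\\ \dot u&u\end{pmatrix}\begin{pmatrix}u&v\\ \dot u&\dot v\end{pmatrix},$$
with all entries evaluated at $L_n$. Since $u\dot v-\dot uv=1$, its trace is $2+4\dot u(L_n)v(L_n)=O(1)$. Hence $\chi_n=O(1/L_n)$.
\end{proof}

\subsection{The conclusion}

We use the following result of Eswarathasan and Nonnenmacher~\cite[Section 1]{EN}. Let $c$ be a hyperbolic closed geodesic on a compact surface, with Lyapunov exponent $\chi$. For every $C>2\pi\chi$, there is a normalized family $(\psi_\hbar)$ that converges to $\delta_c$ and satisfies
$$\|(\hbar^2\Delta+1)\psi_\hbar\|\leq C\frac{\hbar}{|\log\hbar|}$$
for small $\hbar$. (The expansion rate in~\cite{EN} refers to the Hamiltonian $|\xi|^2$, so it equals $2\chi$.)

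By lemma~\ref{l:ncp}, the geodesics $c_n$ of lemma~\ref{l:closed} are hyperbolic. We apply this result to $c_n$ with $C=7\chi_n$, and we take a diagonal sequence $\hbar_n\to0$. Since $\chi_n\to0$, the resulting states satisfy~\eqref{quasi}, and they converge to $\mu=\frac12(\delta_\gamma+\delta_{-\gamma})$. This measure has zero entropy. The curvature is $-1$ along $\gamma$, so $\Lambda(\mu)=1$. \qed

\appendix

\section{Entropy and topological pressure}\label{s:pressure}

Let $\mathcal M$ be the compact convex set of $g^t$-invariant probability measures on $S^*M$. The topological pressure of a continuous function $F$ is
$$\mathcal P(F):=\sup_{\nu\in\mathcal M}\left(h_{KS}(\nu,g)+\int F\,d\nu\right).$$
A set $E\subset S^*M$ is $(T,\varepsilon)$-separated if the orbits of any two of its points are more than $\varepsilon$ apart, in the Sasaki metric, at some time in $[0,T]$. The variational principle~\cite{BR,Wa} implies that, for all $\varepsilon,\delta'>0$, there is $C$ such that every $(T,\varepsilon)$-separated set satisfies
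\begin{equation}\label{separated}
\sum_{\rho\in E}\exp\int_0^TF(g^t\rho)\,dt\leq C\,e^{(\mathcal P(F)+\delta')T}.
\end{equation}

The next lemma is a normalized form of the classical duality between entropy and pressure~\cite[Theorem 9.12]{Wa}.

\begin{lemm}\label{l:dual}
For every $\mu\in\mathcal M$ and $\delta>0$, there is $F\in\mathcal C^\infty(S^*M)$ such that
$$F\leq1,\qquad\mathcal P(F)\leq0,\qquad-\int F\,d\mu\leq h_{KS}(\mu,g)+\delta.$$
\end{lemm}

\begin{proof}
The entropy is a bounded affine function on $\mathcal M$. As the flow is $\mathcal C^\infty$, it is upper semicontinuous, by a theorem of Newhouse~\cite{Ne}. Its subgraph is thus closed and convex. The Hahn--Banach theorem gives a continuous $F$ with $h_{KS}(\nu,g)\leq-\int F\,d\nu$ for all $\nu\in\mathcal M$, and with $-\int F\,d\mu<h_{KS}(\mu,g)+\delta$. These properties persist if we replace $F$ by a smooth function slightly below it.

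In particular, $\int F\,d\nu\leq0$ for all $\nu\in\mathcal M$. Limits of long orbital averages are invariant, so $L^{-1}\int_0^LF\circ g^t\,dt\leq1$ everywhere for large $L$. We replace $F$ by this average, which does not change its integrals against invariant measures.
\end{proof}

\end{document}
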